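\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fl}{\mathfrak{l}}
\begin{document}
\title{Asymptotically flat metrics and holonomy at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine the cone at infinity of each end of a complete manifold which
has $|Rm| = o(r^{-2})$ and cone structure at infinity. The end has volume
growth $r^{k+o(1)}$ for an integer $k$. If $k \geq 3$, its cone is the
quotient of $\R^k$ by the closure of a representation of the fundamental
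group of the end. In particular, a simply connected end in dimension $4$
is never asymptotic to a half-plane, which settles the case left open by
Petrunin and Tuschmann. We assume no equation for the metric, no lower
bound on volume, and no control of holonomy.
\end{abstract}
\maketitle

\section{Introduction}
Let $(X,g)$ be a complete, connected, noncompact Riemannian manifold of
dimension $n \geq 3$, and let $r$ be the distance from a base point $p$.
The metric is called {\em asymptotically flat} if
\begin{align}
\label{af}
|Rm_g| = o(r^{-2})
\end{align}
as $r \rightarrow \infty$. It has {\em cone structure at infinity} if
$(X, t^{-2}g, p)$ converges as $t \rightarrow \infty$, in the pointed
Gromov-Hausdorff topology, to a locally compact metric cone based at its
vertex. The second condition is automatic under slightly faster decay,
such as $|Rm| = O(r^{-2-\epsilon})$ \cite{Kasue}.

The cone may have dimension less than $n$. The Taub-NUT metric on $\R^4$
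has cone $\R^3$. The quotient of $\R^3 \times \R$ by a screw motion with
irrational angle has as its cone the half-plane $\R^3/S^1$.

These spaces have been studied from several directions. For their topology
we refer to \cite{Abresch}, \cite{GPZ}, and for flat ends to \cite{ES}.
Under a Euclidean lower bound on volume one obtains ALE ends \cite{BKN},
\cite{TV}. In the collapsed case, circle and torus fibrations at infinity
were constructed in \cite{Minerbe}, \cite{ChenLi}, under faster decay and
a hypothesis on the holonomy of short loops. For Ricci-flat $4$-manifolds
with quadratic curvature decay, it was recently shown in \cite{GI} that
the asymptotic cone is unique and flat.

Petrunin and Tuschmann \cite{PT} proved that an asymptotically flat
manifold with cone structure has finitely many ends. Each end $E$ is a
product $\Sigma \times [0,\infty)$ with $\Sigma$ closed, and has its own
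cone $\cC(E)$. If $E$ is simply connected, they showed that
$\cC(E) = \R^n$ for $n \neq 4$, while for $n = 4$ the cone is $\R^4$,
$\R^3$, or the half-plane $\R \times [0,\infty)$. They left open whether
the half-plane occurs, and conjectured that it does not. Our first result
proves this.

\begin{theorem}
\label{finite}
Let $(X,g)$ be asymptotically flat with cone structure at infinity, and
let $E$ be an end with finite fundamental group. Then
$\cC(E) = \R^k/G$, where $G \subset O(k)$ is a quotient of $\pi_1(E)$, and
either $k = n$, or $n = 4$ and $k = 3$.

In particular, the cone of a simply connected end in dimension $4$ is
$\R^4$ or $\R^3$.
\end{theorem}

This follows from a description of all ends, in all dimensions.

\begin{theorem}
\label{main}
Let $(X,g)$ be asymptotically flat with cone structure at infinity, and
let $E$ be any end. There is an integer $1 \leq k \leq n$ such that
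\begin{align}
\label{growth}
Vol(E \cap B(p,t)) = t^{k + o(1)}
\end{align}
as $t \rightarrow \infty$, and the following holds.

(i) If $k \leq 2$, then $E$ has an infranilmanifold as cross section, and
$\dim \cC(E) \leq k$.

(ii) If $k \geq 3$, there is a homomorphism $h : \pi_1(E) \rightarrow O(k)$
such that
\begin{align}
\cC(E) = \R^k / G, \qquad G = \overline{h(\pi_1(E))}.
\end{align}
The identity component of $G$ is a torus, possibly trivial.
\end{theorem}

\begin{remark}
A local description of the cone as a quotient of Euclidean space is also
the starting point of \cite{PT}. The main new assertion in (ii) is that
all of $G$, including its identity component, comes from $\pi_1(E)$.
Every closed subgroup of $O(k)$ whose identity component is a torus occurs
for some $n$; see Section \ref{examples}.
\end{remark}

\begin{remark}
Condition (\ref{af}) cannot be replaced by a small quadratic bound. For
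every $\epsilon > 0$ there is a complete metric on $\R^4$ with
$\limsup r^2 |Rm| \leq \epsilon$ whose cone is the half-plane
(Proposition \ref{sharp}). So the half-plane cannot be excluded by
looking at one almost flat annulus.
\end{remark}

The method has a noncollapsed analogue in the volume growth theorem of Tian and Viaclovsky
\cite[Section 4]{TV}. They follow a chain of annuli out to infinity. The
area of distance spheres is controlled from one annulus to the next only
up to a factor $1 + o(1)$, and these errors need not be summable. They do
not accumulate because the flat limits of the annuli are rigid, and fix
the area ratio.

We follow the lengths of loops in the collapsed directions.
After rescaling, such a loop has a translational part, which is halved
from one annulus to the next, and a rotational part, which is preserved up
to $o(1)$. Certain loops close up after full turns, and the flat limits fix
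their lengths. When rotation is measured against these loops, the remaining
errors are proportional to the translational part, and form a geometric
series. The rotation angles therefore converge, and this produces $h$.

The paper is arranged as follows. The flat limits are identified in
Section \ref{limits}. In Section \ref{volume} we prove (\ref{growth}) and
part (i) of Theorem \ref{main}. In Section \ref{frames} we describe the
collapse of the frame bundle over a single cross section, using
\cite{Fukaya2}, \cite{CFG}. Different cross sections are compared in
Section \ref{holonomy}, where both theorems are proved. Section
\ref{examples} contains the examples.

\section{Flat limits}
\label{limits}
We fix an end $E$, write $\cC = \cC(E)$, and let $o$ be the vertex. Let
$E_t = (E, t^{-2}g)$. A {\em fixed annulus} in $E_t$ is a region
$\delta \leq r/t \leq \delta^{-1}$ with $\delta$ independent of $t$. On
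such a region the curvature tends to zero. We will often prove a statement
as $t \rightarrow \infty$ by verifying it along a subsequence of an
arbitrary sequence $t_j \rightarrow \infty$.

\subsection{Charts}
Let $q_j \in E_{t_j}$ with $r(q_j)/t_j \rightarrow R > 0$, and let $B$ be
the ball of radius $R/10$ in $T_{q_j}E_{t_j} \cong \R^n$. For large $j$
the exponential map is an immersion on $B$. In suitable coordinates, the
pulled back metrics converge in $C^{1,\alpha}$ to the Euclidean metric. We
recall the following from \cite[Section 3]{Fukaya1}.

\begin{theorem}[Fukaya]
\label{localgroup}
Along a subsequence, the exponential maps converge to a map
$\pi : B \rightarrow \cC$, and the local isometries of $B$ which commute
with them converge to a closed pseudogroup of Euclidean motions. Its
orbits are the fibers of $\pi$, and $\pi$ identifies the quotient locally
isometrically with an open subset of $\cC$. Its Lie algebra $\fn$ is
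nilpotent.
\end{theorem}

We call $\pi$ a {\em chart}. Charts centered at nearby points agree on
their overlap, up to a Euclidean motion. A short geodesic of $\cC$ lifts to
a segment of the same length, and we call such segments {\em horizontal}.

We regard $\fn$ as an algebra of Killing fields. There are Euclidean
coordinates $(z,\zeta) \in \mathbf{C}^s \times \R^d$ in which each
$K \in \fn$ has the form
\begin{align}
\label{killing}
K(z,\zeta) = \big( i\theta_1(K) z_1, \dots, i\theta_s(K) z_s, \tau(K) \big),
\end{align}
where the $\theta_a$ are nonzero linear functionals and
$\tau : \fn \rightarrow \R^d$ is linear. Indeed, the linear parts form a
nilpotent subalgebra of $\mathfrak{so}(n)$, so they commute and can be
diagonalized together. Choose $K_0$ with all $\theta_a(K_0) \neq 0$, and
choose the origin so that $K_0$ has the form (\ref{killing}). Since
$\mathrm{ad}\,K_0$ is nilpotent on $\fn$ and invertible on translations of
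$\mathbf{C}^s$, no element of $\fn$ has a translational component in
$\mathbf{C}^s$.

\subsection{The distance function}
In a chart, let $u = d(o, \pi(\cdot))$ be the limit of $r/t_j$.

\begin{lemma}
\label{convex}
The functions $u$ and $\psi(v) = \frac{1}{2}(|v|^2 - u(v)^2)$ are convex.
Hence $u \in C^{1,1}$ and $0 \leq \nabla^2 \psi \leq I$. Moreover
$|\nabla u| = 1$.
\end{lemma}
\begin{proof}
Fix $v \in B$. Let $w$ lie on the ray from $o$ through $\pi(v)$, with
$w \neq o$ and $w \neq \pi(v)$. Shortest paths from $w$ to points near
$\pi(v)$ stay away from $o$. The Hessian comparison theorem in $E_{t_j}$
therefore passes to the limit, and $D = d(w, \pi(\cdot))$ satisfies
\begin{align*}
\nabla^2 D^2 \leq 2I, \qquad \nabla^2 D \leq D^{-1} I
\end{align*}
near $v$, in the barrier sense. Let $\delta = d(o,w)$. If $\delta < u(v)$,
then $(\delta + D)^2$ touches $u^2$ from above at $v$. If $\delta > u(v)$,
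then $\delta - D$ touches $u$ from below at $v$. Letting
$\delta \rightarrow 0$ in the first case and $\delta \rightarrow \infty$ in
the second, we obtain the two convexity statements. Finally, $u$ is
$1$-Lipschitz and grows at unit rate along lifts of radial geodesics.
\end{proof}

\begin{proposition}
\label{model}
In every chart, $u$ is the distance to a submanifold
$\mathcal{O} \subset \R^n$ of one of the following types.

(a) $\mathcal{O}$ is an affine subspace. In coordinates
$(x,y) \in \R^k \times \R^m$ with $\mathcal{O} = \{x = 0\}$, we have
$\fn = \R^m \oplus \ft$, where $\R^m$ acts by translations in $y$ and
$\ft \subset \mathfrak{so}(k)$ is abelian.

(b) $\mathcal{O}$ is a round cylinder $S^1 \times \R^{n-2}$, and $B$ lies
outside it.
\end{proposition}
\begin{proof}
Consider the map
\begin{align*}
\phi(v) = \nabla \psi(v) = v - u \nabla u.
\end{align*}
It commutes with the pseudogroup. Since $\cC$ is a cone, $u^2/2$ has second
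derivative $1$ along every horizontal segment, so $\psi$ is affine there.
A differentiable convex function has constant gradient along any segment
on which it is affine. Thus $\phi$ is constant on horizontal segments.

Fix $v$. Near $v$, the fiber of $\pi$ through $v$ is the local orbit of
$\exp \fn$, because the pseudogroup is closed. If $v'$ is close to $v$, and
$\gamma v$ is the point of this orbit nearest to $v'$, then the segment from
$v'$ to $\gamma v$ is horizontal. Therefore
\begin{align}
\label{focal}
\phi(v') = \gamma \phi(v).
\end{align}
As $B$ is connected, $\phi(B)$ lies in a single orbit $\mathcal{O}$ of
$\exp \fn$.

Now suppose all the $\mathbf{C}$-coordinates $v_a$ of $v$ are nonzero, so
that $\fn$ acts freely near $v$, and put $w = \phi(v)$. By (\ref{focal}),
$\phi$ is a smooth submersion to $\mathcal{O}$ near $v$. Its differential
sends $K(v)$ to $K(w)$ and vanishes on the orthogonal complement of
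$\fn(v) = \{K(v) : K \in \fn\}$. Since $d\phi = \nabla^2 \psi$ is
symmetric,
\begin{align}
\label{tangent}
\ker d\phi_v = (T_w \mathcal{O})^{\perp}, \qquad
T_w \mathcal{O} \subset \fn(v).
\end{align}
The same holds at all nearby points $v'$ of $\phi^{-1}(w)$. These points
therefore fill an open subset of $v + (T_w\mathcal{O})^{\perp}$.

Suppose $w_a \neq 0$, and choose $K$ with $\theta_a(K) \neq 0$. By
(\ref{tangent}), $K(w) = K'(v')$ for some $K' \in \fn$, and so $v'_a$ is a
real multiple of $w_a$ for all these $v'$. It follows that the vector
$i w_a$ in the $a$-th factor is orthogonal to $(T_w\mathcal{O})^{\perp}$,
that is, tangent to $\mathcal{O}$. With $c_a = |w_a|$ and $V = \tau(\fn)$,
we conclude that
\begin{align*}
\mathcal{O} = \{ |z_1| = c_1 \} \times \dots \times \{ |z_s| = c_s \}
\times (\zeta_0 + V).
\end{align*}
By (\ref{tangent}) and (\ref{killing}), $\fn$ contains the translations
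along $V$. It also contains the rotation of the $a$-th factor whenever
$c_a > 0$.

If $c_a > 0$, write $v_a = \nu w_a$. Applying $d\phi$ to this rotation, we
see that $1/\nu$ is an eigenvalue of $\nabla^2 \psi$, so $\nu \geq 1$. Also
$v - w = u \nabla u$ is orthogonal to $V$. Hence $w$ is the point of
$\mathcal{O}$ nearest to $v$. By continuity, on all of $B$ we have
$|z_a| \geq c_a$ and
\begin{align}
\label{uformula}
u^2 = \sum_a (|z_a| - c_a)^2 + \mathrm{dist}(\zeta, \zeta_0 + V)^2.
\end{align}
In particular, $u$ is real analytic in every chart.

If all $c_a$ vanish, we are in case (a). Suppose that $c_1 > 0$. If
$\mathcal{O}$ is a hypersurface, we are in case (b). Otherwise, choose a
point of $B$ at which the other terms in (\ref{uformula}) have sum
$\kappa^2 > 0$. Move from it along the segment which decreases $|z_1|$ to
$c_1$, and cover the corresponding geodesics in $E_{t_j}$ by a chain of
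charts. By analyticity, (\ref{uformula}) persists along the chain. Thus
$u \geq \kappa$ on the segment, the charts have a definite size, and the
chain reaches the endpoint. The last chart contains points with
$|z_1| < c_1$, where the function $u$ given by (\ref{uformula}) is not
convex. This contradicts Lemma \ref{convex}.
\end{proof}

\section{Volume growth}
\label{volume}
We first replace $r$ by a smooth function.

\begin{lemma}
\label{smoothr}
There is a smooth function $\rho = (1 + o(1))r$ on $E$ such that
$\rho/t_j$, its gradient and its Hessian converge to those of $u$ in every
chart.
\end{lemma}
\begin{proof}
On a fixed annulus of $E_t$, lift $r/t$ by the exponential map, and average
it over balls of radius $\delta$ against a smooth kernel depending on the
squared distance. For fixed $\delta$, Hessian comparison shows that the
result converges in every chart, with two derivatives, to the Euclidean
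mollification of $u$. The functions $u$ of Proposition \ref{model} are
smooth with uniform bounds. So we obtain convergence to $u$ if
$\delta \rightarrow 0$ slowly as $t \rightarrow \infty$. Do this for
$t = 2^j$. After scaling, consecutive functions differ by $o(1)$ in $C^2$,
and we join them with cutoffs depending on these functions.
\end{proof}

Since $|\nabla \rho| \rightarrow 1$, for large $t$ the level set
$\Sigma_t = \{\rho = t\}$ is a closed connected hypersurface, and the flow
of $\nabla \rho / |\nabla \rho|^2$ identifies the end with
$\Sigma \times [t_0, \infty)$. We call this the {\em radial flow}. We always
give $\Sigma_t$ the metric induced from $E_t$. Its diameter is bounded.
Indeed, it is covered by a bounded number of small balls of $E_t$, because
$\cC$ is locally compact, and short paths can be pushed into $\Sigma_t$ by
the radial flow with bounded distortion.

\begin{proposition}
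\label{integer}
There is an integer $k$ such that every chart is of type (a), with
$\mathcal{O}$ of codimension $k$. For this $k$, (\ref{growth}) and part (i)
of Theorem \ref{main} hold.
\end{proposition}
\begin{proof}
In a chart of type (a) we have $u \Delta u = k - 1$. In a chart of type (b),
with a cylinder of radius $c$, we have $u \Delta u = u/(u+c)$. Any two
points of a fixed annulus are joined by a bounded chain of charts, and $u$
is analytic. So along a subsequence, all charts have the same type and the
same $k$ or $c$.

Let $\mu(t)$ be the average of $\rho \Delta \rho$ over $\Sigma_t$. It
follows that $\rho \Delta \rho = \mu(t) + o(1)$ on $\Sigma_t$, and that the
limit points of $\mu$ lie in $[0,1] \cup \{2, \dots, n-1\}$. Since $\mu$ is
continuous, either it converges to an integer which is at least $2$, or all
its limit points lie in $[0,1]$. In the second case the formulas above give
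\begin{align*}
\mu(st) = \frac{s \mu(t)}{1 + (s-1)\mu(t)} + o(1),
\end{align*}
uniformly for $1 \leq s \leq 2$. The iterates of $\mu \mapsto 2\mu/(1+\mu)$
converge to $1$ uniformly on compact subsets of $(0,1]$. Hence $\mu(t)$
tends to $1$ if it does not tend to $0$. In all cases
$\mu(t) \rightarrow k-1$ for an integer $k$. This excludes type (b), and
proves the first assertion.

The first variation of area, in the metric $g$, now gives
\begin{align*}
\frac{d}{dt} \log Area_g (\Sigma_t) = \frac{k - 1 + o(1)}{t},
\end{align*}
and (\ref{growth}) follows from the coarea formula. Since $\fn$ contains
$\R^{n-k}$, we have $\dim \cC \leq k$. If $k \leq 2$, all but at most one of
the principal curvatures of $\Sigma_t \subset E_t$ tend to zero. By the
Gauss equation, the curvature of $\Sigma_t$ tends to zero. Its diameter is
bounded, so it is an infranilmanifold by the almost flat manifold theorem
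\cite{Gromov}, \cite{Ruh}.
\end{proof}

\section{The frame bundle}
\label{frames}
In this section and the next we assume $k \geq 3$, and put $m = n-k$. Then
\begin{align*}
\Omega = (\R^k \setminus \{0\}) \times \R^m
\end{align*}
is simply connected.

\subsection{Development}
We give the orthonormal frame bundle $FE_t$ the metric defined by its
canonical form and its connection form. The {\em development} of a path in
$FE_t$, starting from a frame $\bar{e}$ of $\R^n$, is the path in $F\R^n$ on
which these two forms take the same values. The inverse operation is called
{\em rolling}.

Let $c$ be a loop in $E_t$ based at the foot of a frame $e$. A lift of $c$
runs from $e$ to $eA$ for some $A \in O(n)$. Its development runs from
$\bar{e}$ to $H(c)\bar{e}A$, where the Euclidean motion $H(c)$ does not
depend on the lift. This is the affine holonomy of $c$, and
$H(cc') = H(c)H(c')$. For a loop in $FE_t$, we let $H$ be the holonomy of
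its projection.

A sequence of paths or homotopies in $E_{t_j}$ or $FE_{t_j}$ is
{\em bounded} if it has uniformly bounded Lipschitz constants and stays
over a fixed annulus. Since the curvature tends to zero, the structure
equations imply the following.

\smallskip
(H1) A bounded homotopy with fixed endpoints moves the endpoint of the
development by $o(1)$.

(H2) Suppose uniformly Lipschitz homotopies with fixed endpoints are rolled
into $FE_{t_j}$, and stay over a fixed annulus. Then the endpoints of the
rolled paths trace a path of length $o(1)$.
\smallskip

Let $e_j$ be a frame over $\Sigma_{t_j}$. By a {\em convergent sequence} we
mean a subsequence along which the chart at $e_j$, the frame bundles over
fixed annuli, and any further objects under discussion converge. We take
coordinates in the chart as in Proposition \ref{model}(a), so that $e_j$
tends to a frame $\bar{e}$ over $S^{k-1} \times \{0\}$. Paths from $e_j$
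will be developed from $\bar{e}$.

\begin{proposition}
\label{global}
For a convergent sequence, there is a closed subgroup
$\Gamma \subset O(k) \times \mathrm{Isom}(\R^m)$, with Lie algebra
$\R^m \oplus \ft$, such that the limit of $FE_{t_j}$ over
$\cC \setminus \{o\}$ is $\Gamma \backslash F\Omega$. The developments of
bounded paths from $e_j$ subconverge to lifts of their limits. The group
$\Gamma$ is the set of limit points of $H(c_j)$, where $c_j$ are bounded
loops in $\Sigma_{t_j}$.
\end{proposition}
\begin{proof}
A bounded sequence of paths is covered by a bounded chain of charts. In
each chart the connections converge, so the developments subconverge. By
analyticity, $u = |x|$ along the whole chain, and the limit lies in
$F\Omega$. For the same reason, a given path in $F\Omega$ stays over a fixed
annulus when it is rolled.

Roll the horizontal lift of a path in $\Omega$, and take the limit of the
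endpoints. Since $\Omega$ is simply connected, (H2) shows that the result
depends only on the endpoint of the path. Extending $O(n)$-equivariantly,
we obtain a map $\hat{\pi}$ from $F\Omega$ onto the limit of the frame
bundles. Locally it is the map induced by a chart, so locally it is the
quotient by $\fn$.

Suppose that $\hat{\pi}(\gamma e') = \hat{\pi}(e')$ for a frame $e'$ and a
Euclidean motion $\gamma$. If we roll the same path from two frames at
distance $o(1)$, the results stay at distance $o(1)$. Therefore $\gamma$
preserves $|x|$, and $\hat{\pi} \circ \gamma = \hat{\pi}$ everywhere. These
motions form the required group $\Gamma$.

The limit of a bounded sequence of loops is closed, so limit points of
$H(c_j)$ lie in $\Gamma$. Conversely, given $\gamma \in \Gamma$, roll a path
in $S^{k-1} \times \R^m$ from the foot of $\bar{e}$ to the foot of
$\gamma \bar{e}$. Close it up using a path of length $o(1)$ in the frame
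bundle, and push it into $\Sigma_{t_j}$. The holonomy tends to $\gamma$.
\end{proof}

The group $\bar{\Gamma} = \Gamma/\R^m$ is a compact subgroup of
$O(k) \times O(m)$, with identity component $T = \exp \ft$. Let $G$ be its
projection to $O(k)$. Then $T$ is also the identity component of $G$.
Dividing by $O(n)$ and adding the vertex, we find that
\begin{align}
\label{cone}
\cC = \R^k / G.
\end{align}

Let $P_t$ be a component of the restriction of $FE_t$ to $\Sigma_t$, chosen
continuously in $t$. The radial flow and parallel transport define
uniformly Lipschitz diffeomorphisms $R_t : P_t \rightarrow P_{2t}$.

\begin{corollary}
\label{unique}
As $t \rightarrow \infty$, $P_t$ converges to a closed Riemannian manifold
$Y$ with finite fundamental group, and $R_t$ is an $o(1)$ Gromov-Hausdorff
approximation.
\end{corollary}
\begin{proof}
By Proposition \ref{global}, each limit of the $P_t$ is a component of
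\begin{align}
\label{Y}
\Gamma \backslash \big( S^{k-1} \times \R^m \times O(n) \big)
= \bar{\Gamma} \backslash \big( S^{k-1} \times O(n) \big).
\end{align}
This is a manifold because the action is free, and its fundamental group is
finite because $k \geq 3$. A compact Lie group has only countably many
conjugacy classes of closed subgroups \cite{Palais}, so there are only
countably many possible limits. On the other hand, the set of limit points
of the continuous precompact family $P_t$ is connected. Hence it is a single
point. In the limit, $R_t$ is the map
\begin{align}
\label{radial}
(x,y,A) \mapsto (x, y/2, A),
\end{align}
which induces the identity on (\ref{Y}).
\end{proof}

\subsection{Fibrations}
We use the fibration theorem in the following form; see \cite{Fukaya2} and
\cite[Sections 2--4]{CFG}.

\begin{theorem}[Fukaya, Cheeger-Fukaya-Gromov]
\label{fibration}
Let $P_j$ be closed connected Riemannian manifolds of a fixed dimension, with
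uniform bounds on the curvature and each of its derivatives. Suppose they
converge in the Gromov-Hausdorff topology to a closed Riemannian manifold
$Y$. For large $j$, there are fiber bundles $\Phi_j : P_j \rightarrow Y$
such that

(i) $\Phi_j$ is an $o(1)$ Gromov-Hausdorff approximation, it is a Riemannian
submersion up to a factor $1 + o(1)$, and $|\nabla d\Phi_j|$ is bounded;

(ii) each fiber has diameter $o(1)$, and is an infranilmanifold covered by a
nilmanifold with bounded degree. Up to a factor $1 + o(1)$, its metric is
induced by a left-invariant metric of uniformly bounded curvature.
\end{theorem}

To apply this to $P_t$, we must first smooth the metric. Make the annulus
$1/4 < \rho/t < 4$ complete, with bounded curvature, by a conformal factor
which depends on $\rho$ and equals $1$ for $1/3 < \rho/t < 3$. Run the Ricci
flow of \cite{Shi} for a short time $\tau$. The metric moves by
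$O(\sqrt{\tau})$ in $C^1$. On the annulus $1/2 < \rho/t < 2$, the maximum
principle bounds the curvature by $o(1) + O(\tau^N)$ for every $N$, where
$o(1)$ refers to $t \rightarrow \infty$ with $\tau$ fixed. By interpolation
with Shi's estimates, the same bound holds for each derivative of the
curvature.

Now let $\tau \rightarrow 0$ slowly, and mollify $\rho$ in the new metric as
in Lemma \ref{smoothr}. The new level set is a $C^1$-small graph over
$\Sigma_t$, and the two connections differ by $o(1)$. This gives a metric on
$P_t$ with the required bounds, within a factor $1 + o(1)$ of the original
one. The difference between the two metrics will play no role.

From now on $t_j = 2^j$, and we write $P_j$, $\Sigma_j$, $R_j$ for
$P_{t_j}$, $\Sigma_{t_j}$, $R_{t_j}$. Two $o(1)$ approximations from $P_j$
to $Y$ differ, up to $o(1)$, by an isometry of $Y$. Composing the $\Phi_j$
successively with isometries, we may therefore assume that
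\begin{align}
\label{coherent}
\sup_{P_j} d \big( \Phi_{j+1} \circ R_j , \Phi_j \big) \rightarrow 0.
\end{align}

Fix $y_0 \in Y$, let $F_j = \Phi_j^{-1}(y_0)$, and choose $e_j \in F_j$. Join
$R_j e_j$ to $e_{j+1}$ by a path of length $o(1)$. By (\ref{coherent}),
$\Phi_{j+1} \circ R_j$ is homotopic to $\Phi_j$ along short geodesics. So
$R_j$ and these paths identify the homotopy sequences of all the fibrations
with a single exact sequence
\begin{align}
\label{exact}
\pi_2(Y) \stackrel{\partial}{\longrightarrow} \Lambda \longrightarrow
\pi_1(P) \longrightarrow \pi_1(Y), \qquad \Lambda = \pi_1(F_j, e_j).
\end{align}
Explicitly, a loop $c$ in $F_j$ corresponds to the loop obtained by pushing
$R_j c$ into $F_{j+1}$ along short horizontal paths. The groups
$\pi_1(\Sigma_j)$ are identified with $\pi_1(E)$ in the same way. As in any
fibration, the image of $\partial$ is central.

By Theorem \ref{fibration}(i) and Gronwall's inequality, we also have

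\smallskip
(H3) Horizontal lifts of uniformly Lipschitz homotopies in $Y$, starting from
bounded loops in $P_j$, are bounded.

\subsection{Loops in the fiber}
We give $\R^m \oplus \ft$ the inner product induced by the orbit through
$\bar{e}$. The two summands are orthogonal. The number $\ell = \dim \ft$ is
the same for all convergent sequences, since $m + \ell = \dim F_j$.

\begin{proposition}
\label{fiber}
For large $j$, $F_j$ is a nilmanifold. Let $\fl$ be the Lie algebra of the
simply connected nilpotent group in which $\Lambda$ is a lattice, and let
$|\cdot|_j$ be the norm on $\fl$ given by Theorem \ref{fibration}(ii). Along
a convergent sequence there are linear isometries
\begin{align*}
L_j = (a_j, b_j) : (\fl, |\cdot|_j) \rightarrow \R^m \oplus \ft
\end{align*}
with the following properties.

(i) If $c_j$ are bounded loops in $F_j$ with classes $\lambda_j \in \Lambda$,
then $|\log \lambda_j|_j$ is bounded. If the developments of $c_j$ converge,
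the limit is a path $(\exp \sigma(s))\bar{e}$, where $\sigma$ is a path in
$\R^m \oplus \ft$ from $0$ to $\lim L_j \log \lambda_j$.

(ii) Every point of $\R^m \oplus \ft$ is the limit of $L_j \log \lambda_j$
for some such loops.
\end{proposition}
\begin{proof}
Let $N_j$ be the universal cover of $F_j$, with its left-invariant metric.
The scalar curvature of a nilpotent group is $-1/4$ times the sum of the
squares of its structure constants in an orthonormal basis. So these
constants are bounded, and in exponential coordinates the $N_j$ subconverge
to a simply connected nilpotent group $N_\infty$.

By Proposition \ref{global}, bounded paths in $F_j$ develop in the limit into
the orbit of $\bar{e}$ under $\R^m \times T$. By (H1), this defines a map
\begin{align*}
\mathrm{dev} : N_\infty \rightarrow (\R^m \times T)\bar{e}.
\end{align*}
The fibers have bounded second fundamental form and the same dimension as
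the orbit, so in charts they converge to it in $C^1$. Thus $\mathrm{dev}$ is
a local isometry. The orbit is flat, so $N_\infty$ is abelian. The lift of
$\mathrm{dev}$ to $\R^m \oplus \ft$ is an isometry of Euclidean spaces fixing
the origin, and is therefore linear.

Suppose that $F_j$ is not a nilmanifold. Then some deck transformation has a
nontrivial linear part of finite order. Taking a power, we may assume this
linear part has distance at least $1$ from the identity. Composing with a
lattice translation, we may assume that the base point moves by $o(1)$. The
corresponding loops are short, so their holonomy tends to the identity. In
the limit we get a nontrivial isometry $\alpha$ of $N_\infty$ which fixes the
origin and satisfies $\mathrm{dev} \circ \alpha = \mathrm{dev}$. This is
impossible.

We let $L_j$ be the linear isometry found above, composed with the
orthonormal coordinates on the Lie algebra of $N_j$. Then (i) holds by
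construction, and (ii) holds because $\mathrm{diam}\, F_j \rightarrow 0$.
\end{proof}

\section{Holonomy at infinity}
\label{holonomy}
We now compare the norms $|\cdot|_j$ on the fixed vector space $\fl$. Angles
between subspaces at stage $j$ are measured with $|\cdot|_j$.

\subsection{From one annulus to the next}
\begin{lemma}
\label{step}
For large $j$ there are orthogonal splittings $\fl = S_j \oplus U_j$, with
$\dim U_j = \ell$, such that
\begin{align}
\label{halving}
|\xi + \eta|_{j+1}^2 = (1 + o(1))
\Big( \frac{1}{4} |\xi|_j^2 + |\eta|_j^2 \Big)
\end{align}
for $\xi \in S_j$ and $\eta \in U_j$. The angle between $S_j$ and $S_{j+1}$
tends to zero. Along any convergent sequence, $L_j S_j \rightarrow \R^m$ and
$L_j U_j \rightarrow \ft$.
\end{lemma}
\begin{proof}
Take a convergent sequence. By (\ref{radial}), the sequence obtained on
replacing $j$ by $j+1$ has the same $\bar{\Gamma}$ and $\bar{e}$. After
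passing to a subsequence, let $L'_j$ be its isometries, defined on
$(\fl, |\cdot|_{j+1})$.

Let $c_j$ be bounded loops in $F_j$, with classes $\lambda_j$. Pushing
$R_j c_j$ into $F_{j+1}$ gives bounded loops with the same classes. By
(\ref{radial}), their limiting development is that of $c_j$ with the
$\R^m$-component halved. Proposition \ref{fiber}(i) gives
\begin{align*}
L'_j \log \lambda_j
= \big( \tfrac{1}{2} a_j \log \lambda_j, \ b_j \log \lambda_j \big) + o(1).
\end{align*}
By Proposition \ref{fiber}(ii), we may apply this to elements for which
$L_j \log \lambda_j$ tends to any given basis vector. Hence
\begin{align}
\label{transition}
L'_j L_j^{-1} \rightarrow \tfrac{1}{2} I_{\R^m} \oplus I_{\ft}.
\end{align}

Since the convergent sequence was arbitrary, $m$ eigenvalues of
$|\cdot|_{j+1}^2$ with respect to $|\cdot|_j^2$ tend to $1/4$, and $\ell$ of
them tend to $1$. Let $S_j$ and $U_j$ be the corresponding sums of
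eigenspaces. Then (\ref{halving}) and the last assertion hold. Applying the
last assertion to the shifted sequence, we get
$L'_j S_{j+1} \rightarrow \R^m$. By (\ref{transition}),
$L_j S_{j+1} \rightarrow \R^m$, which proves the statement about angles.
\end{proof}

The errors in (\ref{halving}) need not be summable. The next lemma gives a
subspace on which they nevertheless do not accumulate.

\begin{lemma}
\label{pinned}
(i) Let $s \in \pi_2(Y)$. Along any convergent sequence,
$L_j \log \partial s$ converges to an element of the kernel of
$\exp : \ft \rightarrow T$.

(ii) There is a subspace $W \subset \fl$ such that, along any convergent
sequence, $L_j|_W$ converges to an isomorphism onto $\ft$. In particular,
the norms $|\cdot|_j$ are uniformly equivalent on $W$, and the angle between
$W$ and $U_j$ tends to zero.
\end{lemma}
\begin{proof}
Represent $s$ by a fixed Lipschitz homotopy from the constant loop at $y_0$
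to itself. Lift it horizontally, starting with the constant loop at $e_j$.
By (H3) the lift is bounded, and it ends with a loop in $F_j$ representing
$\partial s$. Developing the loops of this homotopy, we obtain in the limit a
lift of $s$ to $S^{k-1} \times \R^m \times O(n)$. Proposition \ref{fiber}(i)
now shows that
\begin{align*}
L_j \log \partial s \rightarrow \partial_\infty s,
\end{align*}
where
\begin{align*}
\partial_\infty : \pi_2(Y) \rightarrow \pi_1(\Gamma)
= \ker (\exp : \ft \rightarrow T)
\end{align*}
is the boundary map of the principal $\Gamma$-bundle in (\ref{Y}). This
proves (i).

The image of $\partial$ is central, so $\log \partial$ is additive. It
extends to a linear map on the finite dimensional space
$\pi_2(Y) \otimes \R$. The total space of the principal bundle has finite
fundamental group, so $\partial_\infty$ has finite cokernel. Thus
$\partial_\infty \otimes \R$ maps onto $\ft$, and its kernel is a rational
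subspace of codimension $\ell$. There are only countably many such subspaces,
so we may choose one $\ell$-dimensional subspace $W_0$ complementary to all
of them. Then $W = \log \partial (W_0)$ has the required property. The last
sentence of (ii) follows because every subsequence contains a convergent one.
\end{proof}

\subsection{Convergence of the rotation angles}
For the rest of this section we fix one convergent sequence, and with it
$\Gamma$, $G$, $T$ and the maps $L_j = (a_j, b_j)$. The proof of the next
proposition uses all large $j$, not only those in this sequence. It is a form
of the usual construction of the stable subspace of a linear cocycle.

\begin{proposition}
\label{frozen}
There is a linear map $b : \fl \rightarrow \ft$, independent of $j$, such
that along the convergent sequence
\begin{align}
\label{bconv}
|b_j(\xi) - b(\xi)| \leq \epsilon_j |\xi|_j \quad
\mbox{ for all } \xi \in \fl,
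\end{align}
where $\epsilon_j \rightarrow 0$.
\end{proposition}
\begin{proof}
By Lemma \ref{pinned}, $\fl = S_j \oplus W$ for large $j$, and the summands
are almost orthogonal. Let $Q_j$ be the projection onto $W$ along $S_j$, and
fix a norm $\Vert \cdot \Vert$ on $W$. Given $\xi \in \fl$, put
$\xi_j = \xi - Q_j \xi \in S_j$. Then
\begin{align*}
Q_{j+1}\xi - Q_j \xi = Q_{j+1} \xi_j, \qquad
\xi_{j+1} = \xi_j - Q_{j+1}\xi_j.
\end{align*}
The angle between $S_j$ and $S_{j+1}$ tends to zero, and $\Vert \cdot \Vert$
is uniformly equivalent to each $|\cdot|_j$ on $W$. Together with
(\ref{halving}), this gives, for large $j$,
\begin{align*}
\Vert Q_{j+1}\xi - Q_j \xi \Vert \leq \delta_j |\xi_j|_j, \qquad
|\xi_{j+1}|_{j+1} \leq \frac{2}{3} |\xi_j|_j,
\end{align*}
with $\delta_j \rightarrow 0$ independent of $\xi$. Summing the geometric
series, we see that $Q_j$ converges to a projection $Q$ onto $W$, and
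\begin{align*}
\Vert Q\xi - Q_j \xi \Vert
\leq 3 \Big( \sup_{i \geq j} \delta_i \Big) |\xi_j|_j = o(1) |\xi|_j.
\end{align*}
In particular $\Vert Q\xi \Vert \leq C |\xi|_j$. Let
$\beta : W \rightarrow \ft$ be the limit of $L_j|_W$, and put
$b = \beta \circ Q$. Since $L_j S_j \rightarrow \R^m$, we have
\begin{align*}
b_j(\xi) = b_j(Q_j \xi) + o(1)|\xi|_j = \beta(Q\xi) + o(1)|\xi|_j.
\end{align*}
\end{proof}

For $\lambda \in \Lambda$, we define
\begin{align*}
\chi(\lambda) = \exp b(\log \lambda) \in T.
\end{align*}
By (\ref{bconv}) and Proposition \ref{fiber}(ii), the set $b(\log \Lambda)$
is dense in $\ft$. Therefore
\begin{align}
\label{dense}
\overline{\chi(\Lambda)} = T.
\end{align}
By (\ref{bconv}) and Lemma \ref{pinned}(i), $\chi(\partial s) = 1$ for every
$s \in \pi_2(Y)$. Since $\partial s$ is central and $b$ is linear,
\begin{align}
\label{descends}
\chi(\lambda \cdot \partial s) = \chi(\lambda).
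\end{align}

For a loop $c$, let $H^0(c)$ be the $k \times k$ block of the linear part of
$H(c)$ which corresponds to $\R^k$. For bounded loops, all limit points of
$H^0(c_j)$ lie in $G$.

\begin{proposition}
\label{homotopyinv}
Let $c_j$ be bounded loops in $\Sigma_j$, based at the foot of $e_j$. Suppose
that the class of $c_j$ in $\pi_1(E)$ is the image of
$\lambda_j \in \Lambda$. Then
\begin{align*}
H^0(c_j) = \chi(\lambda_j) + o(1).
\end{align*}
In particular, $H^0(c_j) \rightarrow I$ if the $c_j$ are null-homotopic.
\end{proposition}
\begin{remark}
No bound on $\lambda_j$, or on the size of a null-homotopy, is assumed.
\end{remark}
\begin{proof}
The loop $c_j$ has a closed lift $\hat{c}_j$ which is homotopic to
$\lambda_j$ in $P_j$. We may take it to be the parallel lift followed by a
path in the fiber $SO(n)$. Since $\pi_1(SO(n))$ is finite, we may assume that
the $\hat{c}_j$ are bounded.

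The loops $\Phi_j \circ \hat{c}_j$ are uniformly Lipschitz and
null-homotopic in the fixed closed manifold $Y$. By the Arzel\`a-Ascoli
theorem, they have uniformly Lipschitz null-homotopies. By (H3), there are
bounded homotopies from $\hat{c}_j$ to bounded loops in $F_j$, with classes
$\lambda'_j$. Using (H1), Proposition \ref{fiber}(i) and (\ref{bconv}), we
obtain
\begin{align*}
H^0(c_j) = \exp b_j(\log \lambda'_j) + o(1) = \chi(\lambda'_j) + o(1).
\end{align*}
The elements $\lambda_j$ and $\lambda'_j$ have the same image in $\pi_1(P)$.
Hence $\chi(\lambda'_j) = \chi(\lambda_j)$, by (\ref{exact}) and
(\ref{descends}).
\end{proof}

\subsection{Completion of proof}
It remains to pass from $\Lambda$ to the whole fundamental group.

\begin{lemma}
\label{boundedreps}
Every $\gamma \in \pi_1(E)$ is represented by bounded loops $c_j(\gamma)$ in
$\Sigma_j$, based at the foot of $e_j$.
\end{lemma}
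\begin{proof}
We claim that for large $j$, the radial flow takes each path of length at
most $20$ in $\Sigma_j$ to a path in $\Sigma_{j+1}$ which is homotopic, with
fixed endpoints, to one of length at most $14$.

Consider any sequence of such paths, and apply Proposition \ref{global} at
their initial points. The developments subconverge to a path in the simply
connected manifold $S^{k-1} \times \R^m$. They can therefore be deformed in
$\Omega$, by uniformly Lipschitz homotopies with fixed endpoints, to paths
which converge in $C^1$ to a shortest geodesic of $S^{k-1} \times \R^m$. The
two components of this geodesic have lengths at most $\pi$ and $20$. Roll the
homotopies, correct the endpoints using (H2), and apply the radial flow. By
(\ref{radial}), the resulting paths in $\Sigma_{j+1}$ have length at most
$\pi + 10 + o(1)$. This proves the claim.

Let $l_j$ be the least length of a based loop in $\Sigma_j$ representing
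$\gamma$. Cut such a loop into pieces of length at most $20$. Allowing for
the change of base point, we get $l_{j+1} \leq \frac{7}{10} l_j + 15$ for
large $j$. So $l_j$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{integer}, only (ii) remains. Since $\pi_1(E)$ is
countable, we may pass to a further subsequence along which
\begin{align*}
h(\gamma) = \lim H^0(c_j(\gamma)) \in G
\end{align*}
exists for every $\gamma$. The loops
$c_j(\gamma) c_j(\gamma') c_j(\gamma\gamma')^{-1}$ are bounded and
null-homotopic. By Proposition \ref{homotopyinv}, $h$ is a homomorphism. The
same proposition shows that $h$ takes the image of $\lambda \in \Lambda$ to
$\chi(\lambda)$. By (\ref{dense}), the closure of $h(\pi_1(E))$ contains $T$.

Let $A \in G$. By Proposition \ref{global}, $A = \lim H^0(c_j)$ for some
bounded loops $c_j$. The image of $\Lambda$ has finite index in $\pi_1(P)$,
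because $\pi_1(Y)$ is finite. The image of $\pi_1(P)$ has index at most $2$
in $\pi_1(E)$. So after passing to a subsequence, there is a fixed $\gamma$
such that the class of $c_j \, c_j(\gamma)^{-1}$ lies in the image of
$\Lambda$ for all $j$. Proposition \ref{homotopyinv} gives
$A \, h(\gamma)^{-1} \in T$. Thus $h(\pi_1(E))$ is dense in $G$, and the
theorem follows from (\ref{cone}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
An infranilmanifold of positive dimension has infinite fundamental group, so
$k \geq 3$. By Theorem \ref{main}, $G = h(\pi_1(E))$ is finite. Hence $T$ is
trivial, $\bar{\Gamma}$ is finite, and $\dim \fl = m$. From (\ref{Y}) we get
$\pi_2(Y) = \pi_2(S^{k-1})$.

The group $\pi_1(P)$ is finite, so by (\ref{exact}) the image of $\partial$
has finite index in $\Lambda$. Its logarithms therefore span $\fl$, and
\begin{align*}
n - k = \dim \fl \leq \mathrm{rank}\, \pi_2(S^{k-1}).
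\end{align*}
The right hand side is $1$ if $k = 3$, and $0$ if $k > 3$.
\end{proof}

\section{Examples}
\label{examples}
We first check that Theorem \ref{main}(ii) gives the exact list of cones. Let
$G \subset O(k)$ be a closed subgroup whose identity component $T$ is a
torus. Choose a free group $\mathcal{F}$ of finite rank and a homomorphism
$\mathcal{F} \rightarrow G$ with dense image, and let $\mathcal{R}$ be the
preimage of $T$. By \cite{AK}, $\Pi = \mathcal{F}/[\mathcal{R},\mathcal{R}]$
is the fundamental group of a closed flat manifold $\R^m/\Pi$. The
homomorphism descends to $\Pi$, and $(\R^k \times \R^m)/\Pi$ is a complete
flat manifold with cone $\R^k/G$.

We end with the example mentioned in the introduction. It is a twisted form
of the Taub-NUT end; metrics on $\R^4$ of related type appear in
\cite{Unnebrink}, \cite{PT}.

\begin{proposition}
\label{sharp}
For every $\epsilon > 0$, there is a complete metric on $\R^4$ with
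$\limsup r^2 |Rm| \leq \epsilon$ whose cone at infinity is the half-plane.
\end{proposition}
\begin{proof}
On $S^3$, use coordinates $\theta \in [0,\pi]$ and
$\varphi_1, \varphi_2 \in \R/2\pi\mathbf{Z}$, where the $\varphi_1$-circle
closes up at $\theta = 0$ and the $\varphi_2$-circle closes up at
$\theta = \pi$. Fix a cutoff function $\kappa(\theta)$ equal to $0$ near $0$
and to $1$ near $\pi$. Let $\sigma$ be an irrational number close to $1$, and
put
\begin{align*}
\omega = d\varphi_1 - \sigma \, d\varphi_2, \qquad
\eta = d\varphi_2 + \sigma^{-1} \kappa \, \omega, \qquad
f = (1 - \kappa + \sigma^{-1}\kappa) \sin \theta.
\end{align*}
On $[1,\infty) \times S^3$, consider
\begin{align*}
g = dr^2 + r^2 ( d\theta^2 + f^2 \omega^2 ) + \eta^2.
\end{align*}
Near $\theta = 0$ we have $f\omega = \sin\theta \,(d\varphi_1 - \sigma
d\varphi_2)$ and $\eta = d\varphi_2$. Near $\theta = \pi$ we have
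$f\omega = -\sin\theta \,(d\varphi_2 - \sigma^{-1} d\varphi_1)$ and
$\eta = \sigma^{-1} d\varphi_1$. So $g$ is smooth, and we extend it
arbitrarily over the unit ball.

Locally, $g$ is a connection metric with fibers of constant size over the
cone on $d\theta^2 + f^2\omega^2$. This surface has curvature
$1 + O(|\sigma - 1|)$. The curvature form of the connection is
$d\eta = \sigma^{-1}\kappa' d\theta \wedge \omega$, and it satisfies
$|d\eta| = O(r^{-2})$ and $|\nabla d\eta| = O(r^{-3})$. O'Neill's formulas
give
\begin{align*}
|Rm_g| \leq C |\sigma - 1| r^{-2} + O(r^{-3}).
\end{align*}
The lines $\omega = 0$ are dense in the $(\varphi_1,\varphi_2)$-torus, and
their length element does not grow with $r$. These tori therefore have
diameter $o(r)$, and the cone at infinity is $dr^2 + r^2 d\theta^2$ with
$0 \leq \theta \leq \pi$.
\end{proof}

\end{document}
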